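\documentclass[prl,onecolumn,amsmath,amssymb]{revtex4}

\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\myIm}{\mathop{\mathrm{Im}}}

\begin{document}

\title{Radial collapse in boson-fermion mixtures is never super-slow}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every global radial solution of the three-dimensional Zakharov-type model of an all-repulsive boson-fermion mixture is bounded in the energy norm, at any energy, with or without a trap. Collapse therefore always takes a finite time. It is stable under radial perturbations, and it is possible exactly when the boson repulsion is weaker than the fermion-induced attraction at the center. The results include the classical Zakharov system, for which infinite-time blow-up had been excluded only at negative energy.
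\end{abstract}

\maketitle

\emph{Introduction.-} Quantum degenerate mixtures of bosons and fermions \cite{Truscott} can collapse when the two species attract each other \cite{Modugno}. A large Fermi cloud also mediates an attraction between the bosons when the species repel \cite{TW}. On this basis Prytula, Konotop, P\'erez-Garc\'{\i}a and Vekslerchik \cite{PKPV} proposed two scenarios for mixtures with only repulsive interactions. One is an early collapse in finite time, which they conjectured from a short-time expansion. The other is a \emph{super-slow} collapse, in which a radial solution exists for all times and grows without bound.

Their model generalizes the Zakharov system \cite{Zakharov}, for which the choice between these scenarios is an old problem. Merle \cite{Merle} showed that radial solutions of negative energy blow up in finite or in infinite time. The same alternative appears in the classification of radial solutions below \cite{GNW} and slightly above \cite{GN} the ground state energy. The finite-time criteria of Refs.~\cite{Merle,GanGuo} rest on an additional hypothesis about the evolution. Very recently Yin \cite{Yin} constructed particular solutions that blow up in finite time, and Liu \cite{Liu} proved finite-time blow-up for all radial data of negative energy. Liu's theorem, the closest to our work, concerns a homogeneous medium without boson-boson interaction. It leaves infinite-time blow-up open at zero and positive energy.

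Here we exclude super-slow collapse of radial solutions \emph{at every energy}. We allow any boson-boson repulsion, a harmonic trap and an inhomogeneous Fermi cloud. The main result, Theorem 3, bounds a solution in terms of its two conserved quantities and the time separating it from the ends of its lifespan. We also find the exact range of couplings for which collapse occurs, decide which data collapse below the ground state energy, and show that the collapse time depends continuously on the data.

\emph{The model.-} We write the dimensionless nonlinear Zakharov system of Ref.~\cite{PKPV} as
\begin{subequations}\label{NZS}
\begin{align}
 iu_t&=-\tfrac12\Delta u+Vu+(n+g\rho)u,\qquad \rho=|u|^2,\label{schr}\\
 n_t&=-\nabla\cdot(a\mathbf v),\qquad \mathbf v_t=-\nabla(bn+\rho),\label{wave}
\end{align}
\end{subequations}
with $\boldsymbol x\in\R^3$ and $r=|\boldsymbol x|$. Here $u$ is the condensate wave function, $n$ is the deviation of the fermion density from its unperturbed profile $n_0(r)$, and
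\[
 a=n_0,\qquad b=1/g_0,\qquad g_0=n_0^{1/3}/\alpha ,
\]
with a constant $\alpha>0$. The boson-boson coupling satisfies $g\ge0$ throughout. Unless stated otherwise, the results hold in both of the following settings.

In the \emph{trapped} mixture $V=r^2/2+n_0$. The radial function $n_0$ is smooth on $\R^3$, bounded with all its derivatives, and bounded away from zero. In the \emph{homogeneous} mixture a rescaling and a phase factor give $V=0$ and $n_0=g_0=1$. The classical Zakharov system, with any sound speed, reduces to the homogeneous case with $g=0$.

The background enters through three constants: $G=\sup g_0$, the least sound speed $c=\inf\sqrt{ab}$, and a length $\ell$ such that
\begin{equation}\label{ell}
 \frac{|b_r|}{b}\le\frac{|a_r|}{a}\le\frac{r}{\ell\sqrt{\ell^2+r^2}} .
\end{equation}
Any small $\ell$ will do, because $b_r/b=-a_r/(3a)$ and $|a_r|\le C\min(r,1)$. In the homogeneous case $G=c=1$ and $\ell=\infty$.

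Let $A=-\frac12\Delta+V$, with domain $\Sigma=\{u\in H^2:Vu\in L^2\}$. We take data in the space $\cX$ of \emph{radial} triples $(u,n,\mathbf v)\in\Sigma\times H^1\times H^1$, where $\mathbf v=v(r)\boldsymbol x/r$. Writing $\norm{\cdot}_p$ for the $L^p$ norm, we measure a solution by
\[
 K=\norm{\nabla u}_2,\qquad \cE=K+\norm{V^{1/2}u}_2+\norm n_2+\norm v_2 .
\]
The following local theory is proved in the Appendix. Each datum has a unique solution, continuous in $\cX$ and $C^1$ in $L^2$, on a maximal interval $(T_-,T_+)\ni0$. On any compact subinterval, solutions with nearby data exist and depend continuously on the data. Finally,
\begin{equation}\label{cont}
 T_+<\infty\quad\Longrightarrow\quad\limsup_{t\to T_+}\cE(t)=\infty ,
\end{equation}
and likewise for $T_-$. Super-slow collapse would mean that $T_+=\infty$ and $\cE$ is unbounded on $[0,\infty)$.

\emph{Conserved quantities.-} Equations (\ref{NZS}) conserve the boson number $N=\norm u_2^2$ and the energy
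\begin{equation}\label{H}
 H=\int\Big(\tfrac12|\nabla u|^2+V\rho+\Phi+\tfrac12av^2\Big),\qquad
 \Phi=\tfrac12g\rho^2+n\rho+\tfrac12bn^2 .
\end{equation}
Integrals with no indicated measure are over $\R^3$. Completing the square in $n$ gives
\begin{equation}\label{Phi}
 \Phi\ge\tfrac12(g-g_0)\rho^2,\qquad \Phi\ge\tfrac14bn^2-G\rho^2 .
\end{equation}
We shall use the Gagliardo-Nirenberg inequality with its best constant $C_1$ \cite{Weinstein}, and the radial inequality of Strauss \cite{Strauss}:
\begin{equation}\label{GNS}
 \norm\rho_2^2\le C_1N^{1/2}K^3,\qquad
 r^2\rho\le\frac{N^{1/2}K}{2\pi},\qquad
 \int r^2\rho^2\le\frac{N^{3/2}K}{2\pi}.
\end{equation}
By Eqs.~(\ref{H})--(\ref{GNS}), a bound on $K$ controls the whole energy norm:
\begin{equation}\label{EK}
 \cE^2\le C\big(H+GC_1N^{1/2}K^3\big).
\end{equation}

\emph{Averaged virial inequality.-} The mere existence of a solution on a time interval limits its mean kinetic energy there.

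\emph{Lemma 1. Let $[t_0-\tau,t_0+\tau]\subset(T_-,T_+)$ and $0<L\le\min(c\tau/5,\ell/2)$. Let $\bar K^2$ be the mean of $K^2$ over this interval with weight $\delta^4$, where $\delta(t)=\tau-|t-t_0|$. Then}
\begin{equation}\label{virial}
 \tfrac12\bar K^2-B\bar K\le3H+\frac{25N}{4L^2},\qquad
 B=\frac{5N^{1/2}L}{\tau}+\frac{2GN^{3/2}}{L^2}.
\end{equation}

The proof starts from Merle's virial \cite{Merle}. The multiplier below, and the device of shrinking its radius linearly in time against a power weight, are due to Liu \cite{Liu}. We let the radius vanish at both ends of the interval. This removes the initial data from the estimate and makes it useful for either sign of $H$.

Put $\gamma=L/\tau$, $R(t)=\gamma\delta(t)\le\ell/2$, and
\[
 \sigma=\frac{R}{\sqrt{R^2+r^2}},\qquad s=1-\sigma^2,\qquad \psi=r\sigma=R\sqrt s .
\]
The smooth vector field $\sigma\boldsymbol x$ has divergence $h=\sigma^3+2\sigma$, so $3-h=(1-\sigma)(3+\sigma+\sigma^2)$. Direct calculation gives
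\begin{equation}\label{weights}
 \psi_r=\sigma^3,\qquad |\psi_t|=\gamma s^{3/2},\qquad
 2s\le3-h\le3s,\qquad \Delta h=-15\sigma^7/R^2 .
\end{equation}
Let $j=\myIm(\bar uu_r)$, $p=j+nv$ and $Z=\int\psi p$. For fixed $R$, Eqs.~(\ref{NZS}) and integration by parts yield
\begin{align*}
 \frac{d}{dt}\int\psi j&=\int\Big[\psi_r|u_r|^2-\tfrac14\rho\Delta h-\psi\rho(V_r+n_r)+\tfrac12gh\rho^2\Big],\\
 \frac{d}{dt}\int\psi nv&=\int\Big[\big(\tfrac12\psi_r-\psi/r\big)av^2+\tfrac12hbn^2
 -\tfrac12\psi(a_rv^2+b_rn^2)-\psi n\rho_r\Big].
\end{align*}
These steps are legitimate in $\cX$, since $\sigma\boldsymbol x$ and its derivatives are bounded. The two mixed terms add up to $\int hn\rho$. Restoring the time dependence of $R$ and subtracting $3H$, we obtain
\begin{align}\label{Zdot}
 \dot Z-3H=\int\Big[&\psi_tp-\big(\tfrac32-\sigma^3\big)|u_r|^2-\big(\tfrac32+\sigma-\tfrac12\sigma^3\big)av^2-(3-h)\Phi\nonumber\\
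 &-(3V+\psi V_r)\rho-\tfrac14\rho\Delta h-\tfrac12\psi(a_rv^2+b_rn^2)\Big].
\end{align}
By Eq.~(\ref{ell}), $\psi|a_r|\le sa/2$ and $\psi|b_r|\le sb/2$. In particular $3V+\psi V_r\ge0$. By Eqs.~(\ref{Phi}) and (\ref{weights}), $(3-h)\Phi\ge\frac12sbn^2-3Gs\rho^2$. Using also $s\le r^2/R^2$ and Eq.~(\ref{GNS}), we find
\begin{equation}\label{Zineq}
 \dot Z\le3H-\tfrac12K^2-\int\big(\tfrac14sbn^2+av^2\big)
 +\frac{3GN^{3/2}K}{2\pi R^2}+\frac{15N}{4R^2}+\int\psi_tp .
\end{equation}
When we differentiate $\delta^4Z$, the terms containing $p$ are at most $\delta^4$ times
\[
 \int\Big(|\psi_t|+\frac{4\psi}{\delta}\Big)|p|\le5\gamma\int\sqrt s\,|p|
 \le5\gamma N^{1/2}K+\int\big(\tfrac14sbn^2+av^2\big),
\]
because $5\gamma\le c\le\sqrt{ab}$. The acoustic terms cancel against those in Eq.~(\ref{Zineq}), leaving
\[
 \frac{d}{dt}(\delta^4Z)\le\delta^4\Big[3H-\tfrac12K^2+5\gamma N^{1/2}K
 +\frac{3GN^{3/2}K}{2\pi R^2}+\frac{15N}{4R^2}\Big]\qquad(t\neq t_0).
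\]
The function $\delta^4Z$ is continuous and tends to zero at $t_0\pm\tau$. Hence the weighted mean of the bracket is nonnegative. The weighted means of $R^{-2}$ and $R^{-4}$ are $5/(3L^2)$ and $5/L^4$. The Cauchy-Schwarz inequality and $3\sqrt5/(2\pi)<2$ now give Eq.~(\ref{virial}).

\emph{Non-collapsing solutions.-} For a homogeneous mixture with $g<1$ and $N>0$ define
\[
 K_*=\frac{2}{3(1-g)C_1N^{1/2}},\qquad H_*=\frac{K_*^2}{6}.
\]
These are the values of $K$ and $H$ on the ground state standing wave with $N$ bosons, for which $n=-\rho$, $v=0$, and $u$ optimizes the Gagliardo-Nirenberg inequality.

\emph{Theorem 1. A solution is global and $\cE$ is bounded if (i) $g\ge g_0(0)$, or if (ii) the mixture is homogeneous, $g<1$, $H<H_*$ and $K(0)<K_*$.}

In case (i), smoothness and radial symmetry give $g_0(r)-g\le Cr^2$. Equations (\ref{H})--(\ref{GNS}) then imply $\frac12K^2\le H+CN^{3/2}K$, so $K$ is bounded. Case (ii) is the familiar barrier argument \cite{PKPV,GNW}. The same equations give
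\begin{equation}\label{barrier}
 H\ge\frac{K^2}{2}-\frac{K^3}{3K_*},
\end{equation}
and the right side equals $H_*$ at $K=K_*$. Thus $K(t)$ cannot reach $K_*$ when $H<H_*$. In both cases Eqs.~(\ref{EK}) and (\ref{cont}) finish the proof.

\emph{Collapsing solutions.-} Lemma 1 provides a converse to each part of Theorem 1.

\emph{Theorem 2. (i) If $g<g_0(0)$, then for every $N>0$ there are smooth data with arbitrarily short lifespan. Explicitly, $T_+-T_-\le2\tau$ whenever $0<\tau\le5\ell/(2c)$ and}
\begin{equation}\label{early}
 -3H>\frac N2\Big(c+\frac{50\,GN}{c^2\tau^2}\Big)^2+\frac{625\,N}{4c^2\tau^2}.
\end{equation}
\emph{(ii) In a homogeneous mixture with $g<1$, every solution with $H<H_*$ and $K(0)>K_*$ collapses in finite time in both time directions. Its lifespan is bounded in terms of $g$, $N$ and $H$ alone. This includes all data with $N>0$ and $H\le0$.}

If $T_+-T_->2\tau$, Lemma 1 applies for some $t_0$. The left side of Eq.~(\ref{virial}) is at least $-B^2/2$, which for $L=c\tau/5$ contradicts Eq.~(\ref{early}). To satisfy Eq.~(\ref{early}), take a radial $\varphi\in C_c^\infty$ with $\norm\varphi_2^2=N$, and set $u=\lambda^{3/2}\varphi(\lambda\boldsymbol x)$, $n=-g_0\rho$, $v=0$. Then
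\[
 H=\tfrac12\big[g-g_0(0)\big]\norm\varphi_4^4\,\lambda^3+O(\lambda^2)\to-\infty\qquad(\lambda\to\infty).
\]
This proves (i), and with it the existence of early collapse conjectured in Ref.~\cite{PKPV}. At fixed $N$ the lifespan is $O(|H|^{-1/4})$ as $H\to-\infty$.

In case (ii), Eq.~(\ref{barrier}) keeps $K(t)>K_*$, so $\bar K\ge K_*$. The left side of Eq.~(\ref{virial}) is then at least $\frac12K_*^2-BK_*-\frac12B^2$. Therefore $T_+-T_->2\tau$ implies
\[
 0<3(H_*-H)\le BK_*+\frac{B^2}{2}+\frac{25N}{4L^2}\qquad\text{for all }0<L\le\tau/5 .
\]
With $L=\sqrt\tau$ the right side tends to zero as $\tau\to\infty$, which bounds $\tau$. Finally, $N>0$ and $H\le0$ force $K\ge3K_*/2$ by Eq.~(\ref{barrier}).

\emph{Absence of super-slow collapse.-} At general energy there is no barrier to keep $K$ large, and Lemma 1 alone would allow ever higher and shorter bursts. Our main result excludes them.

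\emph{Theorem 3. For each $E>0$ there is a constant $C$, depending only on $E$ and the coefficients of Eqs.~(\ref{NZS}), such that every radial solution with $N\le E$ and $H\le E$ satisfies}
\begin{equation}\label{main}
 \cE(t)\le\exp\big[C/D(t)^3\big],\qquad D(t)=\min(1,\;t-T_-,\;T_+-t),
\end{equation}
\emph{throughout its lifespan. In particular, if $T_+=\infty$, then $\cE(t)\le e^C$ for all $t\ge1$.}

We shall show that the total variation of the logarithm of the acoustic energy is controlled by $\int K^2dt$, which is the quantity bounded by Lemma 1. This requires an estimate of $\norm u_\infty$ with no loss of derivatives. Let $\cL=i\partial_t+\frac12\Delta$.

\emph{Lemma 2. If $f\in L^2(\R;H^2)\cap H^1(\R;L^2)$ is radial in $\boldsymbol x$, then, with an absolute constant $C$,}
\begin{equation}\label{endpoint}
 \int_\R\norm{f(t)}_\infty^2\,dt\le C\,\norm{\nabla f}_{L^2(\R^4)}\,\norm{\cL f}_{L^2(\R^4)} .
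\end{equation}

This is a counterpart of the critical $L^2_tL^\infty_x$ estimate for free waves, which holds for radial data and fails in general \cite{GLNY}. We prove it by the square function method for maximal operators \cite{Stein}. Write
\[
 f(t,r)=\int_\R\int_0^\infty e^{-i\omega t}\,\frac{\sin kr}{kr}\,F(\omega,k)\,dk\,d\omega,
 \qquad \mu=\frac{\omega-k^2/2}{k}.
\]
By density we may take $F$ bounded, with compact support in $k>0$. By Plancherel's theorem, the space-time $L^2$ norms of $\nabla f$, $\Delta f$ and $\cL f$ are a fixed multiple of the $L^2(d\omega\,dk)$ norms $\norm F$, $\norm{kF}$ and $\norm{\mu F}$. We must bound the $L^2_tL^\infty_x$ norm of $f$ by $CW$, where $W^2=\norm F\,\norm{\mu F}$.

Outside the region $\Gamma=\{k^2/4\le\omega\le k^2\}$ we have $|\mu|\ge k/4$. For that part of $F$ the bound follows by integrating Agmon's inequality $\norm f_\infty^2\le C\norm{\nabla f}_2\norm{\Delta f}_2$ in time. We may thus assume that $F$ is supported in $\Gamma$.

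For a symbol $m(r,\omega,k)$ define
\[
 f_m(t,r)=\iint e^{-i\omega t}mF\,dk\,d\omega,\qquad
 [m]^2=\sup_{(\omega,k)\in\Gamma}\int_0^\infty|m|^2\,\frac{dr}{r}.
\]
On $\Gamma$ we have $|\mu|\ge|k-k_0|/2$ with $k_0=\sqrt{2\omega}$. We apply Plancherel's theorem in $t$, Carlson's inequality $\norm y_1^2\le2\pi\norm y_2\norm{(k-k_0)y}_2$ in $k$, and the Cauchy-Schwarz inequality in $\omega$. For each $r$ this gives
\begin{equation}\label{trace}
 \int_\R|f_m(t,r)|^2dt\le8\pi^2\,\norm{mF}\,\norm{m\mu F}.
\end{equation}
Consequently $\iint|f_m|^2\,dt\,dr/r\le8\pi^2[m]^2W^2$. If $m$ vanishes at $r=0$, then $\sup_r|f_m|^2\le2\int_0^\infty|f_m|\,|r\partial_rf_m|\,dr/r$, and so
\begin{equation}\label{square}
 \int_\R\sup_r|f_m|^2dt\le16\pi^2\,[m]\,[r\partial_rm]\,W^2 .
\end{equation}

Take a smooth dyadic partition $\sum_{\nu\ge0}\beta_\nu(z)=1$ of $z\ge0$. Here $\beta_0$ is supported in $[0,2]$, $\beta_\nu$ is supported in $[2^{\nu-1},2^{\nu+1}]$ for $\nu\ge1$, and $|\beta_\nu|+|z\beta_\nu'|\le C$. Decompose
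\[
 \frac{\sin kr}{kr}=e^{-\omega r^2}+\sum_{\nu\ge0}m_\nu,\qquad
 m_0=\beta_0(kr)\frac{\sin kr}{kr}-e^{-\omega r^2},\qquad
 m_\nu=\beta_\nu(kr)\frac{\sin kr}{kr}\quad(\nu\ge1).
\]
On $\Gamma$, both $|m_0|$ and $|r\partial_rm_0|$ are at most $C\min\{(kr)^2,(kr)^{-2}\}$. For $\nu\ge1$ we have $|m_\nu|\le C2^{-\nu}$ and $|r\partial_rm_\nu|\le C$, on a set of $dr/r$ measure $\ln4$. Thus $[m_\nu][r\partial_rm_\nu]\le C2^{-\nu}$ for all $\nu$. By Eq.~(\ref{square}), the $L^2_tL^\infty_x$ norms of the $f_{m_\nu}$ sum to at most $CW$.

Since $\omega>0$ on $\Gamma$, the remaining symbol $e^{-\omega r^2}$ produces the Poisson integral of the function $t\mapsto f(t,0)$ at height $r^2$. Its supremum over $r$ is bounded by the Hardy-Littlewood maximal function of $f(\cdot,0)$. The maximal theorem and Eq.~(\ref{trace}) with $m=1$ bound its $L^2_t$ norm by $CW$. This proves Lemma 2.

For the rest of this section constants may depend on $E$ and on the coefficients. Define
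\[
 \Lambda^2=1+\int(bn^2+av^2),\qquad S=\norm u_\infty,\qquad K_1=1+K .
\]

\emph{Lemma 3. For every smooth $\eta(t)\ge0$ with compact support in $(T_-,T_+)$,}
\begin{equation}\label{growth}
 \int\eta^2\Big|\frac{d}{dt}\ln\Lambda\Big|\,dt\le C\int\big(\eta^2K_1^2+\dot\eta^2\big)\,dt .
\end{equation}

Equation (\ref{wave}) gives $\Lambda\dot\Lambda=-\int a\mathbf v\cdot\nabla\rho$, and hence
\begin{equation}\label{Ldot}
 |\dot\Lambda|\le CSK .
\end{equation}
Equation (\ref{H}) gives $\frac12K^2+\frac12g\norm\rho_2^2\le E+C\Lambda\norm\rho_2$. We use this twice. Together with $\norm\rho_2\le CK^{3/2}$ it bounds $K$. After multiplication by $g$ it is a quadratic inequality for $g\norm\rho_2$. Both steps rely on $g\ge0$, and they yield
\begin{equation}\label{slave}
 K\le C\Lambda^2,\qquad \norm{n+g\rho}_2\le C\Lambda .
\end{equation}
Let $\chi(r)$ be a smooth cutoff equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. By Eqs.~(\ref{schr}), (\ref{GNS}) and (\ref{slave}),
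\begin{equation}\label{local}
 \norm{\nabla(\chi u)}_2\le CK_1,\qquad
 \norm{\cL(\chi u)}_2\le C(\Lambda S+K_1),\qquad
 S\le\norm{\chi u}_\infty+CK_1 .
\end{equation}

Next we localize in time according to the size of $\Lambda$. Fix a smooth $\vartheta$, with $0\le\vartheta\le1$, equal to $1$ on $[1,2]$ and supported in $[1/2,4]$. For integers $\nu\ge0$ put
\[
 \theta_\nu(t)=\vartheta\big(2^{-\nu}\Lambda(t)\big),\qquad
 I_\nu=\{t:2^{\nu-1}\le\Lambda(t)\le2^{\nu+2}\}.
\]
The function $\theta_\nu$ is $C^1$ and vanishes outside $I_\nu$. By Eqs.~(\ref{Ldot}) and (\ref{slave}), $|\dot\theta_\nu|\le CSK/\Lambda\le C\Lambda S$. Differentiating it therefore costs no more than the term $\Lambda S$ already present in Eq.~(\ref{local}). Apply Lemma 2 to $f=\eta\theta_\nu\chi u$ and multiply by $4^{-\nu}$, which on $I_\nu$ is at most $\min(1,16\Lambda^{-2})$:
\begin{equation}\label{level}
 4^{-\nu}\int\eta^2\theta_\nu^2\norm{\chi u}_\infty^2\,dt
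 \le C\,\norm{\eta K_1}_{L^2(I_\nu)}\,
 \big\Vert\,\eta S/\Lambda+\eta K_1+|\dot\eta|\,\big\Vert_{L^2(I_\nu)} .
\end{equation}
Each $t$ belongs to at most four sets $I_\nu$. Also, since $\Lambda\ge1$, for each $t$ there is a $\nu\ge0$ with $\theta_\nu=1$ and $\Lambda^{-2}\le4^{-\nu}$. Let $J=\norm{\eta S/\Lambda}_{L^2_t}$, which is finite because $H^2\subset L^\infty$, and let $P=\norm{\eta K_1}_{L^2_t}$. Summing Eq.~(\ref{level}) with the Cauchy-Schwarz inequality, and using the last bound in Eq.~(\ref{local}), we get
\[
 J^2\le CP\big(J+P+\norm{\dot\eta}_{L^2_t}\big).
\]
Thus $J\le C(P+\norm{\dot\eta}_{L^2_t})$. By Eq.~(\ref{Ldot}) the left side of Eq.~(\ref{growth}) is at most $CJP$, and Lemma 3 follows.

We can now prove Theorem 3. Fix $t_0$ and apply Lemma 1 with $\tau=D(t_0)/2\le1/2$ and $L=\tau\min(c/5,\ell)$. Then $B\le C\tau^{-2}$, so $\bar K\le C\tau^{-2}$ and
\begin{equation}\label{budget}
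 \int_{|t-t_0|\le\tau/2}K^2\,dt\le C\tau^{-3}.
\end{equation}
In particular $K(t_1)\le C\tau^{-2}$ at some $t_1$ with $|t_1-t_0|\le\tau/4$, and Eq.~(\ref{EK}) gives $\Lambda(t_1)\le C\tau^{-3}$. Choose $\eta\le1$ equal to $1$ for $|t-t_0|\le\tau/4$, supported in $|t-t_0|\le\tau/2$, with $|\dot\eta|\le C/\tau$. Lemma 3 and Eq.~(\ref{budget}) give
\[
 \ln\Lambda(t_0)\le\ln\Lambda(t_1)+C\tau^{-3}\le C'\tau^{-3}.
\]
Equations (\ref{slave}) and (\ref{EK}) turn this into Eq.~(\ref{main}).

The argument for super-slow collapse in Ref.~\cite{PKPV} shows that a solution with $H<0$ must grow without bound \emph{if} it exists for all times. We now see that this premise never holds, and that no other energy allows such growth either.

\emph{Stability of collapse.-} The constant in Theorem 3 is the same for neighboring solutions. As in parabolic problems \cite{Quittner}, such a bound controls the collapse time.

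\emph{Theorem 4. The map $T_+:\cX\to(0,\infty]$ is continuous. In particular, the radial data that collapse in finite time form an open set.}

Lower semicontinuity is part of the local theory. Suppose that upper semicontinuity fails at some datum. Then $T_+<\infty$, and there are data converging to this one whose solutions exist beyond $T_++\epsilon$ for some $\epsilon>0$. Their values of $N$ and $H$ are bounded, and on $[T_+/2,T_+)$ they have $D(t)\ge\min(1,T_+/2,\epsilon)$. Theorem 3 bounds their norms $\cE$ uniformly on this interval. By continuous dependence the limiting solution obeys the same bound, contradicting Eq.~(\ref{cont}).

For the classical Zakharov system, Theorems 3 and 4 hold in the whole radial energy space $H^1\times L^2\times L^2$. In that space the Cauchy problem is locally well posed, with an existence time depending only on the norm \cite{BC}, and solutions are unique \cite{MN}. By Eq.~(\ref{cont}), a datum in $\cX$ thus has the same lifespan in both spaces. Approximating by such data on compact time intervals extends Eq.~(\ref{main}) to finite-energy solutions, and the proof of Theorem 4 then applies unchanged.

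This settles the alternative left open in Refs.~\cite{GNW,GN}. Their ``growup'' solutions are defined by $\limsup_{t\to T_+}\cE=\infty$, with $T_+$ finite or infinite. \emph{All of them collapse in finite time.} For example, Theorem 1.2 of Ref.~\cite{GN} provides solutions that scatter as $t\to-\infty$ and grow up for $t>0$. Hence incoming free waves can produce a singularity in finite time.

\emph{Conclusions.-} A radial solution of Eqs.~(\ref{NZS}) has only two possible futures. Either it collapses at a finite time, which varies continuously with the data, or it obeys for all $t\ge1$ a bound fixed by its boson number and energy. Collapse with all-repulsive interactions is possible if and only if $g<g_0(0)$, and it is then possible for any number of bosons. These statements concern the model (\ref{NZS}), whose linear description of the Fermi sea ceases to be physically accurate near the singularity. We do not claim that the rate in Eq.~(\ref{main}) is optimal. Radial symmetry is used in both Lemma 1 and Lemma 2, and the problem without it remains open.

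\emph{Appendix: local theory.-} We follow the method of differentiating the equation in time \cite{Kato}, and use three linear facts on time intervals $I$ with $|I|\le1$. Below, $L^pL^q$ means $L^p(I;L^q(\R^3))$.

(a) If $iy_t=Ay+f_1+f_2$, then the norm of $y$ in $\mathcal S=C(I;L^2)\cap L^4L^3\cap L^{8/3}L^4$ is bounded by a constant times the sum of its initial $L^2$ norm, $\norm{f_1}_{L^{4/3}L^{3/2}}$ and $\norm{f_2}_{L^{8/5}L^{4/3}}$. These Strichartz estimates hold for any smooth $V\ge0$ whose derivatives of order two and higher are bounded \cite{Cazenave}.

(b) For given $\rho$, Eq.~(\ref{wave}) is a symmetrizable hyperbolic system. The $C(I;H^1)$ norm of $(n,\mathbf v)$ is bounded by a constant times the sum of its initial $H^1$ norm and $\norm\rho_{L^1(I;H^2)}$.

(c) One has $\norm u_{W^{2,3}}\le C(\norm{Au}_3+\norm u_3)$. This is the Calder\'on-Zygmund estimate when $V=0$. In the trap it follows from the $L^3$ boundedness of $\partial_i\partial_j(-\Delta+r^2)^{-1}$ \cite{Shen}.

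For existence, let $I=[0,T]$ and $Y=C(I;\Sigma)\cap C^1(I;L^2)$. Given a radial $u\in Y$ with the prescribed initial value, solve Eq.~(\ref{wave}) and set $q=n+g\rho$ and $f=qu$. We have
\[
 \norm f_6\le\norm q_6\norm u_\infty,\qquad
 \norm{f_t}_{3/2}\le\norm{q_t}_2\norm u_6+\norm q_6\norm{u_t}_2 .
\]
By (b), the map $u\mapsto f$ is therefore bounded and Lipschitz on balls of $Y$, uniformly in $T\le1$, for the norm $\norm f_*=\norm f_{L^\infty L^6}+\norm{f_t}_{L^\infty L^{3/2}}$. Interpolation gives $\norm{f(t)-f(0)}_2\le CT^{2/3}\norm f_*$. Now solve $i\tilde u_t=A\tilde u+f$ with $\tilde u(0)=u(0)$. Applying (a) to $\tilde u_t$ and recovering $A\tilde u$ from the equation, we get
\[
 \norm{\tilde u}_Y\le C\big(\norm{u(0)}_\Sigma+\norm{f(0)}_2\big)+CT^{2/3}\norm f_* .
\]
The same estimate holds for differences, and $f(0)$ is fixed by the data. Thus $u\mapsto\tilde u$ is a contraction on a ball, for a time $T$ depending only on the $\cX$ norm of the data. This gives existence, uniqueness and locally Lipschitz dependence, with $u_t\in\mathcal S$.

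To prove Eq.~(\ref{cont}), suppose that $\cE$ is bounded on $[0,T_+)$. Then so are $\norm u_3$, $\norm u_6$, $\norm n_2$ and $\norm\rho_2$. On a compact interval $I\subset[0,T_+)$ put
\[
 M=1+\norm{u_t}_{\mathcal S}+\norm{(n,\mathbf v)}_{C(I;H^1)} .
\]
From $Au=iu_t-qu$ and $\norm q_3\le CM$ we obtain, in turn, $\norm u_\Sigma\le CM$, $\norm q_6\le CM$ and $\norm{Au}_3\le\norm{u_t}_3+CM$. The inequality $\norm{\nabla u}_4^2\le C\norm u_6\norm u_{W^{2,3}}$ and (c) give $\norm\rho_{H^2}\le C(\norm{u_t}_3+M)$. Moreover $\norm{n_t}_2\le CM$ and $|f_t-n_tu|\le(|n|+3g\rho)|u_t|$. By H\"older's inequality,
\[
 \norm\rho_{L^1(I;H^2)}+\norm{n_tu}_{L^{4/3}L^{3/2}}+\norm{f_t-n_tu}_{L^{8/5}L^{4/3}}\le C|I|^{1/4}M .
\]
Facts (a) and (b) now yield $M\le CM_0+C|I|^{1/4}M$, where $M_0$ is the value of $1+\norm{u_t}_2+\norm{(n,\mathbf v)}_{H^1}$ at the left end of $I$. This quantity thus grows by at most a fixed factor over intervals of a fixed small length. If $T_+$ were finite, the $\cX$ norm would stay bounded and the solution would extend beyond $T_+$. Negative times follow from the symmetry $(u,n,\mathbf v)(t)\mapsto(\bar u,n,-\mathbf v)(-t)$.

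\end{document}
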